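# Stationary isothermic interfaces in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Two media with conductivities σ₊ and σ₋ fill ℝᴺ and start at temperatures 1 and 0. Suppose that the temperature on their interface depends only on time. We prove that one medium is a ball, a round cylinder, a slab, a half-space or a periodic array of slabs, unless σ₊ = σ₋ and the interface temperature is identically 1/2. The media are arbitrary measurable sets. In the exceptional case, which contains the helicoid, we prove a Bernstein theorem in every dimension and classify the connected C¹ interfaces in ℝ⁴.

## 1. Introduction

Let $N\ge2$ and $\sigma_\pm>0$. Let $\Omega\subset\mathbb R^N$ be a measurable set such that $\Omega$ and its complement both have positive measure. Put $\chi=\mathbf 1_\Omega$ and $\sigma=\sigma_+\chi+\sigma_-(1-\chi)$, and let $u$ be the bounded solution of
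$$u_t=\operatorname{div}(\sigma\nabla u),\qquad u(\cdot,0)=\chi .$$
For $t>0$, $u$ is continuous and $0<u<1$. The *interface* is the closed set
$$\Sigma=\{x:\ 0<|\Omega\cap B_r(x)|<|B_r|\ \text{ for all }r>0\}.$$
We call $\Omega$ *stationary* if $u(x,t)=a(t)$ on $\Sigma\times(0,\infty)$ for some function $a$. Sets are identified up to null sets.

### Previous results

For different conductivities, the following is known.

- Kang and Sakaguchi [KS] proved that a bounded stationary set of class $C^{2,\alpha}$ is a ball.
- Cavallina, Sakaguchi and Udagawa [CSU] proved that a connected, uniformly $C^6$ interface with *constant* $a$ is a hyperplane.
- Sakaguchi [S] proved, for all $\sigma_\pm$, that a $C^2$ stationary interface has constant mean curvature. This lowers the regularity in both results above to $C^2$. He also deduced that a stationary entire graph is flat if $N\le8$ or if its gradient is bounded.

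For equal conductivities, stationarity means that $|\Omega\cap B_r(x)|$ is independent of $x\in\Sigma$ for every $r$. Magnanini, Prajapat and Sakaguchi [MPS] posed the classification problem; see also [MPeS].

- They settled the bounded case and the case $N=2$. Bucur and Fragalà [BF] treat measurable sets of finite measure.
- In $\mathbb R^3$, a connected interface is a sphere, a circular cylinder or a minimal surface [MPS].
- The case $a\equiv\frac12$ is Cimmino's problem: find the hypersurfaces that bisect every ball centred on them. Nitsche [N] proved that in $\mathbb R^3$ the smooth connected ones are the plane and the helicoid. Bisterzo and Savo [BSv] extended this to three-dimensional space forms. For $N\ge4$ such hypersurfaces are known to be minimal [CSU].

I know of no earlier classification of unbounded interfaces for $N\ge4$ with equal conductivities, or for $N\ge3$ with different conductivities and time-dependent $a$.

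### New results

Call $\Omega$ *standard* if it or its complement is congruent to one of the following:

1. a half-space;
2. $B^k_R\times\mathbb R^{N-k}$, with $1\le k\le N$;
3. $\bigcup_{j\in\mathbb Z}\{jL<x_1<jL+\ell\}$, with $0<\ell<L$.

Standard sets are stationary, because their symmetry groups act transitively on $\Sigma$.

**Theorem 1.** *Let $\Omega$ be a measurable stationary set. If $\sigma_+\ne\sigma_-$, or if $a\not\equiv\frac12$, then $\Omega$ is standard.*

**Theorem 2.** *Let $\Omega$ be stationary, with $\sigma_+=\sigma_-$ and $a\equiv\frac12$.*

*(a) Either $\chi(R\,\cdot)$ converges weak-\* to $\frac12$ as $R\to\infty$, or $\Omega$ is a translate of $\{\phi>0\}$ for a homogeneous harmonic polynomial $\phi$. The second alternative holds if $\liminf_{R\to\infty}R^{1-N}\operatorname{Per}(\Omega;B_R)<\infty$.*

*(b) If $N=4$ and $\Sigma$ is a connected $C^1$ hypersurface, then $\Sigma$ is a hyperplane or the product of a helicoid and a line.*

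**Corollary 3.** *Let $\sigma_\pm$ be arbitrary, and let $\Sigma$ be a connected $C^1$ stationary interface.*

*(a) If $\Sigma$ is an entire graph, it is a hyperplane, in every dimension.*

*(b) If $N\le4$, it is a hyperplane, a sphere, a spherical cylinder or, only when $\sigma_+=\sigma_-$ and $N\geq 3$, a helicoid times $\mathbb R^{N-3}$.*

For connected $C^1$ interfaces one case remains open: $N\ge5$, $\sigma_+=\sigma_-$, $a\equiv\frac12$ and $\chi(R\,\cdot)\rightharpoonup\frac12$. I expect the helicoid times $\mathbb R^{N-3}$ to be the only example, but I do not prove this.

### Notation and quoted results

Let $\nu$ be the unit normal pointing into $\Omega$. Put $A=-d\nu$, $p_j=\operatorname{tr}A^j$, $H=p_1$ and $a_0=\sqrt{\sigma_+}/(\sqrt{\sigma_+}+\sqrt{\sigma_-})$. A *cylinder* is a hypersurface congruent to $S^{k-1}_R\times\mathbb R^{N-k}$ with $2\le k\le N$.

Besides Nitsche's theorem and the microlocal facts stated in Section 5, we use three results.

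**(Q1)** [S, Theorem 1.1]. If, near $x$, the two media lie on the two sides of a $C^2$ interface through $x$, then $u(x,t)=a_0-cH(x)\sqrt t+o(\sqrt t)$ as $t\to0$. Here $c=c(\sigma_\pm)>0$.

**(Q2)** (Levi-Civita and Segre; see [CR].) A connected hypersurface with constant principal curvatures is an open part of a hyperplane or a cylinder.

**(Q3)** (See [DT].) Where $A$ has constant rank, $\ker A$ is integrable. Its leaves are open parts of affine subspaces, and $\nu$ is constant on each leaf.

If the hypersurface in (Q3) is analytic and closed in $\mathbb R^N$, continuation along lines shows that it contains these entire affine subspaces, with $\nu$ constant on each.

## 2. Regularity

Write $\mathbb R^N\setminus\Sigma=\Omega_+\cup\Omega_-$, where $\Omega_\pm$ are open, $\chi=1$ on $\Omega_+$ and $\chi=0$ on $\Omega_-$. For $\lambda>0$ put
$$w_\lambda=\lambda\int_0^\infty e^{-\lambda t}u\,dt,\qquad \hat a(\lambda)=\lambda\int_0^\infty e^{-\lambda t}a\,dt\in(0,1).$$
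Then $w_\lambda$ is continuous, solves $\operatorname{div}(\sigma\nabla w_\lambda)=\lambda(w_\lambda-\chi)$ weakly, and equals $\hat a$ on $\Sigma$. The maximum principle for bounded solutions gives $\pm(w_\lambda-\hat a)>0$ in $\Omega_\pm$.

Set $W_\lambda=\sigma_+(w_\lambda-\hat a)^+-\sigma_-(w_\lambda-\hat a)^-$. A similar substitution appears in [BSk]. We have $\nabla W_\lambda=\sigma\nabla w_\lambda$ almost everywhere, so
$$\Delta W_\lambda=\lambda(w_\lambda-\chi),\qquad \Sigma=\{W_\lambda=0\}.$$
Hence $W_\lambda\in W^{2,p}_{\rm loc}\cap C^{1,\gamma}_{\rm loc}$ for all $p<\infty$ and $\gamma<1$, and $|\nabla W_\lambda|\le C\sqrt\lambda$. Off $\Sigma$, the function $|W_\lambda|$ is positive and superharmonic. Also $|\Sigma|=0$, because $\Delta W_\lambda=0$ almost everywhere on a level set, whereas $\hat a-\chi$ never vanishes.

Write $W=W_1$. Call $x\in\Sigma$ *regular* if $\nabla W(x)\ne0$, and let $\Sigma_{\rm reg}$ be the set of regular points. By Hopf's lemma, a point of $\Sigma$ on the boundary of an open ball disjoint from $\Sigma$ is regular. So $\Sigma_{\rm reg}$ is dense in $\Sigma$.

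The function $Z_\mu=W-W_\mu/\mu$ vanishes on $\Sigma$, and $\Delta Z_\mu=w_1-w_\mu$ is Lipschitz. Therefore
$$Z_\mu\in C^2,\qquad \Delta Z_\mu=\hat a(1)-\hat a(\mu)\quad\text{on }\Sigma. \tag{1}$$
At a regular point, $\nabla Z_\mu\neq0$ for large $\mu$. So $\Sigma_{\rm reg}$ is a $C^2$ hypersurface. By (Q1), $a(0+)=a_0$ and **$H$ has the same value at all regular points.** In particular, $\Sigma_{\rm reg}$ is analytic.

**Lemma 4.** *Let $0\in\Sigma$. Let $P$ be a quadratic form with $\Delta P>0$, and let $K$ be a component of $\{P>0\}$. If $\overline K\cap\overline{B_r}\cap\Sigma=\{0\}$ for some $r>0$, then $0$ is regular.*

*Proof.* For small $\eta>0$,
$$\Delta(|x|^{-\eta}P)=|x|^{-\eta}\big(\Delta P-\eta(N+2-\eta)P/|x|^2\big)\ge0 .$$
The minimum principle gives $|W|\ge c|x|^{-\eta}P$ in $K\cap B_r$ for some $c>0$. If $\nabla W(0)=0$, this contradicts $|W|=O(|x|^{2-\eta/2})$. ∎

In particular, if $\Sigma$ is a $C^1$ hypersurface, all its points are regular: take $P=(\nu\cdot x)^2-\varepsilon|x|^2$.

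**Proposition 5.** *If $a$ is not constant, every point of $\Sigma$ is regular.*

*Proof.* Choose $\mu$ with $\hat a(\mu)\ne\hat a(1)$, and let $0\in\Sigma$. If $\nabla Z_\mu(0)\ne0$, put $P_0=(\nabla Z_\mu(0)\cdot x)^2$. Otherwise put $P_0=\pm D^2Z_\mu(0)x\cdot x$; by (1), the sign can be chosen so that $\Delta P_0>0$.

Let $P=P_0-\varepsilon|x|^2$ with $\varepsilon>0$ small. By Taylor's formula, $Z_\mu\ne0$ on $\{P\ge0\}\setminus\{0\}$ near $0$. Lemma 4 applies. ∎

## 3. The flux through the interface

Put $k_\pm=\sqrt{\lambda/\sigma_\pm}$, $v_+=(1-w_\lambda)/(1-\hat a)$ and $v_-=w_\lambda/\hat a$. In $\Omega_\pm$ we have $\Delta v_\pm=k_\pm^2v_\pm$ and $0<v_\pm<1$, and $v_\pm=1$ on $\Sigma$. On $\Sigma_{\rm reg}$ define $Q_\pm=|\partial_\nu v_\pm|/k_\pm$. Continuity of $\nabla W_\lambda$ gives
$$\sqrt{\sigma_+}\,(1-\hat a)\,Q_+=\sqrt{\sigma_-}\,\hat a\,Q_- . \tag{2}$$

Near a regular point, let $s$ be the signed distance to $\Sigma$, positive in $\Omega$. Then
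$$\Delta=\partial_s^2-h\partial_s+\Delta_s,\qquad h=\sum_{j\ge0}p_{j+1}s^j,$$
where $\Delta_s$ is the Laplacian of the parallel hypersurface. Define functions $\psi_j$, vanishing at $s=0$, by
$$2\partial_s\psi_0=h,\qquad 2\partial_s\psi_{j+1}=\Delta\psi_j+\sum_{l=0}^j\nabla\psi_l\cdot\nabla\psi_{j-l}. \tag{3}$$
Put $b_{j+1}=\partial_s\psi_j|_{s=0}$. The next lemma follows the method of [CSU], which treats vanishing curvatures. Savo [Sv] used a related induction for the constant flow property.

**Lemma 6.** *(a) At each regular point, $Q_\pm\sim1-\sum_{j\ge1}b_j(\pm k_\pm)^{-j}$ as $\lambda\to\infty$.*

*(b) Let $j\ge0$. If $p_1,\dots,p_j$ are constant on $\Sigma_{\rm reg}$, then so is $b_{j+1}-2^{-j-1}j!\,p_{j+1}$. This constant is zero if $p_1=\dots=p_j=0$.*

*Proof.* (a) Take the point as origin. Write $k=k_+$ and $V=\exp(-ks+\sum_{j\le J}k^{-j}\psi_j)$. By (3), $(\Delta-k^2)V=O(k^{-J})$ in $\Omega_+\cap B_r$ for a small fixed $r$. The error $E=v_+-V$ is uniformly bounded there and vanishes on $\Sigma$. By comparison,
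$$|E|\le Ck^{-J}+Ce^{-kr/\sqrt N}\sum_i\cosh(kx_i).$$
So $E$ and $\Delta E$ are $O(k^{2-J})$ in $\Omega_+\cap B_{r/(2\sqrt N)}$. The boundary gradient estimate gives $\nabla E(0)=O(k^{2-J})$, and $J$ is arbitrary. For $v_-$, replace $k$ by $-k_-$ in $V$.

(b) We claim that for $0\le i\le j$,
$$\partial_s\psi_i=\pi_i(s)+2^{-i-1}p_{j+1}\,\partial_s^i(s^j)+O(s^{j-i+1}).$$
Here $\pi_i$ is a polynomial determined by $p_1,\dots,p_j$, and it is zero if they vanish. The claim is clear for $i=0$. Suppose it holds up to some $i<j$. In the formula (3) for $\psi_{i+1}$, every term on the right except $\partial_s^2\psi_i$ is then such a polynomial plus $O(s^{j-i})$. This gives the claim for $i+1$. Finally take $i=j$ and $s=0$. ∎

**Lemma 7.** *A stationary set is standard in each of the following cases.*

*(a) $\chi$ depends on one coordinate only.*

*(b) All points of $\Sigma$ are regular, and each component is a hyperplane or a cylinder.*

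*Proof.* (a) View $\Sigma$ as a subset of $\mathbb R$. The finite endpoints of each complementary interval are regular, so at each of them an interval of the other medium begins. On an interval of length $L\le\infty$ we have $Q_\pm=\tanh(k_\pm L/2)$. Applying (2) at both ends of a bounded interval shows that its two neighbours have equal length. Hence $\Omega$ is standard.

(b) If $H=0$, the components are parallel hyperplanes and (a) applies. Otherwise we may assume $H>0$, by passing to the complement. Every component is then a cylinder of radius $(k-1)/H$ for some $k$, with $\Omega$ on its inner side.

Fix a component $S$, and let $\rho$ be the distance to its axis. No other component lies inside $S$: its axis would have no larger dimension, so its radius would be no smaller. By uniqueness, $w_1$ depends only on $\rho$ inside $S$. It therefore has constant Cauchy data on the outer side of $S$.

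Let $D$ be the component of $\Omega_-$ adjacent to $S$. By unique continuation, $w_1=g(\rho)$ in $D$, where $g$ is a nonconstant analytic solution of the radial equation. On any other component of $\partial D$ we have $g(\rho)=\hat a(1)$, so $\rho$ is constant there. That component would be a larger coaxial cylinder, with a different mean curvature. Hence $\Sigma=S$. ∎

## 4. Proof of Theorem 1 for different conductivities

Write $\log(1-\sum b_jz^j)=-\sum c_jz^j$, so that $c_j-b_j$ is a polynomial in $b_1,\dots,b_{j-1}$ without constant term. By (2) and Lemma 6(a), each function
$$\big(\sigma_+^{j/2}-(-1)^j\sigma_-^{j/2}\big)c_j \tag{4}$$
is constant on $\Sigma_{\rm reg}$. It is zero if $a$ is constant.

Now let $\sigma_+\ne\sigma_-$. Then all $b_j$ are constant, and by Lemma 6(b) so are all $p_j$. By (Q2), each component of $\Sigma_{\rm reg}$ is an open part of a hyperplane or a cylinder. If $a$ is not constant, Proposition 5 and Lemma 7(b) finish the proof.

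Suppose that $a\equiv a_0$. Then all $p_j$ vanish and $\Sigma_{\rm reg}$ is flat. We must exclude edges.

**Each component $C$ of $\mathbb R^N\setminus\Sigma$ is convex.** Let $\delta=\operatorname{dist}(\cdot,\Sigma)$. A point of $\Sigma$ nearest to $x\in C$ is regular, and $\Sigma$ is flat near it. So near $x$, $\delta$ lies below an affine function that agrees with it at $x$. Thus $\delta$ is concave on every segment in $C$.

The set of pairs $(x,y)\in C\times C$ with $[x,y]\subset C$ is open. It is also closed, since $\delta\ge\min(\delta(x),\delta(y))$ on such a segment. So it is all of $C\times C$.

**Each component $F$ of $\Sigma_{\rm reg}$ is a whole hyperplane.** Let $\Pi$ be the hyperplane containing $F$, and let $C_\pm\subset\Omega_\pm$ be the components adjacent to $F$. Let $T_C$ denote the solution of the heat equation in $C$ with initial value 1 and boundary value 0. Then
$$u-a_0=(1-a_0)T_{C_+}(\cdot,\sigma_+t)\ \text{ in }C_+,\qquad u-a_0=-a_0T_{C_-}(\cdot,\sigma_-t)\ \text{ in }C_- .$$
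The transmission condition on $F$ becomes the scale-invariant identity
$$\sqrt{\sigma_+t}\,|\nabla T_{C_+}(x,\sigma_+t)|=\sqrt{\sigma_-t}\,|\nabla T_{C_-}(x,\sigma_-t)|. \tag{5}$$

Suppose $F\ne\Pi$. Take as origin a point of $\Pi\setminus F$ nearest to some point of $F$. The origin is not regular, and it lies on the boundary of an $(N-1)$-ball contained in $F$.

As $R\to\infty$, the convex sets $RC_\pm$ increase to convex cones on opposite sides of $\Pi$. Their closures share a half-hyperplane of $\Pi$. So they are wedges with a common face, of angles $\theta_\pm\in(0,\pi]$. The solutions $T_{RC_\pm}$ increase to those of the wedges. By boundary regularity, their gradients converge at interior points of the common face.

For the wedge of angle $\theta$, let $\Theta_\theta(\rho)$ be the value of $|\nabla T(\cdot,1)|$ on a face at distance $\rho$ from the edge. Then (5) gives
$$\Theta_{\theta_+}(\rho/\sqrt{\sigma_+})=\Theta_{\theta_-}(\rho/\sqrt{\sigma_-})\qquad(\rho>0).$$
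By separation of variables, $\Theta_\theta(\rho)\asymp\rho^{\pi/\theta-1}$ as $\rho\to0$. Hence $\theta_+=\theta_-=\theta$, and $\Theta_\theta$ is invariant under a nontrivial dilation. A positive function with this invariance cannot tend to zero at $0$, so $\theta=\pi$.

Lemma 4, with $P=(\nu\cdot x)^2-\varepsilon|x|^2$ and $\nu\perp\Pi$, now shows that the origin is regular. This is a contradiction.

Thus $\Sigma_{\rm reg}$ is a union of parallel hyperplanes, and so is its closure $\Sigma$. Lemma 7(a) finishes the proof. ∎

## 5. Proof of Theorem 1 for equal conductivities

Rescale time so that $\sigma\equiv1$. Since $a(0+)=\frac12$, the hypothesis says that $a$ is not constant. Now (4) gives no information for even $j$, and we argue globally.

Let $\mathcal X$ be the set of indicator functions of all stationary sets with this same function $a$. By Section 2, their interfaces are closed analytic hypersurfaces with the same mean curvature $H$. Let $G_t$ be the heat kernel.

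### 5.1. Compactness

**Lemma 8.** *Let $\chi_i\in\mathcal X$ have interfaces $\Sigma_i$ that meet a fixed ball. Then a subsequence converges in $L^1_{\rm loc}$ to some $\tilde\chi\in\mathcal X$, and its interfaces converge locally smoothly to $\tilde\Sigma$.*

*Proof.* Pass to a subsequence such that $\chi_i\to\tilde\chi$ weak-\* and $\Sigma_i$ converges locally in the Hausdorff sense to a set $S\neq\emptyset$. The temperatures converge locally smoothly for $t>0$, and $\tilde u=a$ on $S$.

Choose $t$ with $a'(t)\ne0$. Then $\Delta\tilde u(\cdot,t)\ne0$ on $S$. So $S$ lies in a level set of a nonconstant analytic function, and $|S|=0$.

On any closed ball disjoint from $S$, each $\chi_i$ with $i$ large is constant. Hence $\tilde\chi$ is a nonconstant indicator function, the convergence holds in $L^1_{\rm loc}$, and $\tilde\Sigma\subset S$. So $\tilde\chi\in\mathcal X$, and $S\subset\{\tilde W=0\}=\tilde\Sigma$.

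The functions $W$ associated with $\chi_i$ converge in $C^1_{\rm loc}$, and $\nabla\tilde W\ne0$ on $\tilde\Sigma$ by Proposition 5. So near each $x\in\tilde\Sigma$, the set $\Sigma_i$ is a single graph. For some $t$ we have $\nabla\tilde u(x,t)\ne0$. The graphs are level sets of $u_i(\cdot,t)$, so they converge smoothly. ∎

### 5.2. The case where dist(·, Σ) is unbounded

**Decay of $a$.** By passing to the complement, assume that $\Omega_-$ contains arbitrarily large balls touching $\Sigma$. Translate the contact points to the origin and apply Lemma 8. After a rotation, we get $\tilde\chi\in\mathcal X$ that vanishes on $\{x_N<0\}$ and has $0\in\tilde\Sigma$. In particular $H\ge0$. We claim that
$$a(t)\le Ct^{-1/2}. \tag{6}$$

If $H=0$, the strong maximum principle shows that $\tilde\Sigma$ contains $\{x_N=0\}$. By uniqueness, $\tilde u$ depends only on $(x_N,t)$ in the lower half-space. By analyticity this holds everywhere. By Lemma 7(a), and because $a$ is not constant, $\tilde\Omega$ is a slab. So (6) holds.

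If $H>0$, differentiating $\tilde u=a$ twice along $\tilde\Sigma$ gives $H\partial_N\tilde u=-\sum_{i<N}\partial_i^2\tilde u$ at the origin. Since $-\partial_i^2G_t\le G_t/(2t)$, it follows that
$$H\int y_NG_t\tilde\chi\,dy\le(N-1)\int G_t\tilde\chi\,dy=(N-1)a(t).$$
So at least half of the mass of $G_t\tilde\chi$ lies in the slab $0\le y_N\le2(N-1)/H$. This gives (6).

**$\Sigma$ lies on a quadric.** Return to $\chi$, and assume $0\in\Sigma$. For $t\ge1$ we have $a(t)=\int G_t\chi\ge ct^{-N/2}$. By (6), $t^{1/4}a(t)$ is not eventually increasing. So there are $t_i\to\infty$ with
$$|\Delta u(0,t_i)|=|a'(t_i)|\ge a(t_i)/(4t_i).$$
For $|x|\le\sqrt t$, Hölder's inequality for the measure $G_t(y)\,dy$ gives
$$|D^3u(x,t)|\le\int\chi(y)\frac{|D^3G_t(x-y)|}{G_t(y)}\,G_t(y)\,dy\le Ct^{-3/2}a(t)^{1-\frac1{2N}}\le Ct^{-5/4}a(t).$$
Divide $u(\cdot,t_i)-a(t_i)$ by the norm of its second-order Taylor polynomial at $0$. By the last two estimates, a subsequence converges locally uniformly to a nonzero polynomial $P$ of degree at most two. This polynomial vanishes on $\Sigma$.

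**Quadrics of constant mean curvature.** Let $S$ be a component of $\Sigma$ that is not a hyperplane. After a rigid motion and a normalization,
$$P=\tfrac12\sum_{i\le k}\mu_ix_i^2-x_N\quad(k<N)\qquad\text{or}\qquad P=\tfrac12\sum_{i\le k}\mu_ix_i^2-c,$$
with $k\ge1$ and all $\mu_i\ne0$. Put $\xi_i=x_i^2$, $L_j=\sum\mu_i^j\xi_i$ and $\tau=\sum\mu_i$. Then $|\nabla P|^2$ equals $1+L_2$ in the first case and $L_2$ in the second. The mean curvature equation gives
$$(\tau|\nabla P|^2-L_3)^2=H^2|\nabla P|^6 .$$
This is a polynomial identity in $\xi$. It holds on $\mathbb R^k$ in the first case and on $\{L_1=2c\}$ in the second.

If $H\ne0$, comparing degrees shows that $L_2$ is constant on that set. So we are in the second case with all $\mu_i$ equal, and $S$ is a cylinder.

If $H=0$, we reach a contradiction in each of three subcases.

- In the first case, $\tau=0$ and $L_3\equiv0$, which is impossible.
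- In the second case with $c\ne0$, the linear form $\tau L_2-L_3$ is zero. So $\mu_i=\tau$ for all $i$. Then $k=1$ and $S$ is a hyperplane.
- In the second case with $c=0$, $S$ contains a segment of a line through the origin, and hence the whole line. Then $P$ vanishes on $T_0S$, so $P$ is a product of linear forms and $S$ is a hyperplane.

Lemma 7(b) now shows that $\Omega$ is standard.

### 5.3. Mirror points

For $\chi\in\mathcal X$, consider the wave $\Phi=\cos(t\sqrt{-\Delta})\chi$. We use three standard facts [H, Chapters 8, 23 and 24].

**(W1)** The wave front set of $\chi$ is the conormal bundle of $\Sigma$. Consequently, $(x,t;\xi,\tau)\in WF(\Phi)$ if and only if $|\tau|=|\xi|\ne0$, the point $x+t\xi/\tau$ lies on $\Sigma$, and $\xi$ is normal to $\Sigma$ there.

**(W2)** The trace of $\Phi$ on $\Sigma\times\mathbb R$ is well defined. Every covector in its wave front set is the restriction of a covector in $WF(\Phi)$ [H, Theorem 8.2.4].

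**(W3)** Let a null covector define a ray transversal to $\Sigma\times\mathbb R$, and suppose that its restriction is not in the wave front set of the trace. Then it belongs to $WF(\Phi)$ if and only if its mirror image does. This is the law of reflection of singularities [H, Theorem 24.2.1].

By uniqueness for the Laplace transform, the function $a$ determines the spherical means of $\chi$ about every point of $\Sigma$. For a test function $\eta$, the integral $\int\eta(t)\Phi(\cdot,t)\,dt$ is the convolution of $\chi$ with a smooth, compactly supported radial function. Hence
$$\Phi|_{\Sigma\times\mathbb R}=\beta(t), \tag{7}$$
where the distribution $\beta$ is the same for all members of $\mathcal X$.

The wave front set of this trace contains only covectors with zero spatial part. Apply (W1) and (W3) to $(q,d;\omega,-1)$ to obtain the next lemma. Mirror points were used in a similar way by Agranovsky and Quinto [AQ].

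**Lemma 9.** *Let $q\in\Sigma$ and $d>0$, and let $\omega$ be a unit vector with $0<\omega\cdot\nu(q)<1$. Suppose that $q-d\omega\in\Sigma$ and that $\omega$ is normal to $\Sigma$ there. Put $\omega'=\omega-2(\omega\cdot\nu(q))\nu(q)$. Then $q-d\omega'\in\Sigma$, and $\omega'$ is normal to $\Sigma$ there.*

### 5.4. The case where dist(·, Σ) is bounded

By Lemma 8, the closure of the translates of $\chi$ is a compact subset of $\mathcal X$. Choose $\tilde\chi$ in a minimal nonempty closed translation-invariant subset of it. Finitely many translates of any neighbourhood $\mathcal U$ of $\tilde\chi$ cover this minimal set. So the set $\{x:\tilde\chi(\cdot+x)\in\mathcal U\}$ meets every ball of some fixed radius. This is Birkhoff's recurrence argument.

**Proposition 10.** *$\tilde\Sigma$ is flat.*

The idea is that a wave front which has travelled a long distance $s$ is almost flat. Reflection in a curved part of the interface makes it strongly curved. It must then come from a mirror point whose nonzero principal curvatures are all close to $1/s$, which is incompatible with constant mean curvature.

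*Proof.* Suppose that the maximal rank $m$ of $A$ on $\tilde\Sigma$ is positive. Let it be attained at $p_0$, and put $\nu_0=\nu(p_0)$ and $A_0=A_{p_0}$. By recurrence and Lemma 8, there are $R_0,\eta>0$ such that every open ball of radius $R_0$ contains a point $q\in\tilde\Sigma$ with
$$\nu(q)\cdot\nu_0>\tfrac12,\qquad A_q\text{ has }m\text{ eigenvalues of modulus}>\eta. \tag{8}$$

*Step 1: an almost flat front.* Let $c$ map a neighbourhood of $0$ in $\operatorname{range}A_0$ smoothly into $\tilde\Sigma$, with $c(0)=p_0$ and $dc(0)=\mathrm{id}$. Choose linear isomorphisms $L(\xi):\ker A_0\to\ker A_{c(\xi)}$, smooth in $\xi$, with $L(0)=\mathrm{id}$. By (Q3), the point $c(\xi)+L(\xi)y$ lies on $\tilde\Sigma$ and has normal $\nu(c(\xi))$, for every $y\in\ker A_0$.

For large $s$, consider the map
$$(\xi,y,\tau)\longmapsto x=c(\xi/s)+L(\xi/s)y+(s+\tau)\,\nu(c(\xi/s)).$$
As $s\to\infty$, the map $x-p_0-s\nu_0$ converges in $C^1_{\rm loc}$ to the linear isomorphism $-A_0\xi+y+\tau\nu_0$. So it has a smooth inverse on the ball $\mathcal B_s=B_{R_0}(p_0+s\nu_0)$, with uniform $C^1$ bounds.

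Regard $d=s+\tau$ and $\omega=\nu(c(\xi/s))$ as functions of $x\in\mathcal B_s$. Then $x-d\omega\in\tilde\Sigma$, with normal $\omega$, and
$$d=s+O(1),\qquad Dd=O(1),\qquad |\omega-\nu_0|+|D\omega|=O(1/s). \tag{9}$$

*Step 2: reflection.* Condition (8) holds on a nonempty open subset of $\tilde\Sigma\cap\mathcal B_s$. For large $s$ we cannot have $\nu\equiv\omega$ there, by (8) and (9). So $\frac14<\omega\cdot\nu<1$ on a smaller open set.

By Lemma 9, the map $p'(q)=q-d(q)\,\omega'(q)$ sends this set smoothly into $\tilde\Sigma$, and $\omega'$ is a unit normal at $p'$. Let $A'$ be the shape operator at $p'$ for this normal. For $X\in T_q\tilde\Sigma$, put $Y=Dp'(X)$. Then
$$Y=X-(Xd)\,\omega'-d\,D\omega'(X),\qquad D\omega'(X)=-A'Y .$$
It follows that
$$|(I-dA')Y|\le C|X|. \tag{10}$$

On the other hand, the component of $D\omega'(X)$ tangent to $\tilde\Sigma$ at $q$ is $2(\omega\cdot\nu)A_qX+O(|X|/s)$. So $|Y|\ge cs|X|$ for $X$ in the $m$-dimensional range of $A_q$.

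Together with (10), this shows that the symmetric operator $I-dA'$ has at least $m$ eigenvalues of size $O(1/s)$. Thus $A'$ has $m$ eigenvalues of the form $s^{-1}+O(s^{-2})$. Its other eigenvalues vanish, because $m$ is the maximal rank. Therefore
$$|H|=m/s+O(s^{-2})\qquad\text{for all large }s .$$
This is impossible, since $H$ is a constant and $m>0$. ∎

It remains to pass from $\tilde\chi$ back to $\chi$. By Proposition 10, $H=0$. By Lemma 7, $\tilde\Omega$ is a periodic array of slabs. By d'Alembert's formula, $\beta$ in (7) is a periodic step function. It is not constant, because $a$ is not. So it jumps at infinitely many times $s>0$.

Fix such an $s$ and a component $S$ of the original interface $\Sigma$. By (W1) and (W2), for every $q\in S$ one of the points $q\pm s\nu(q)$ lies on $\Sigma$. Both alternatives are closed conditions. So for $r=s$ or $r=-s$, we have $q+r\nu(q)\in\Sigma$ on a nonempty open subset of $S$.

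Put $J(q,r)=\det(I-rA_q)$. At points of this open set where $J\ne0$, the parallel hypersurface is immersed in $\Sigma$. It is therefore minimal, which means $\partial_rJ=0$. By analyticity, $J\,\partial_rJ=0$ on all of $S$ for this $r$.

Thus, for each $q\in S$, the polynomial $r\mapsto J\,\partial_rJ$ has infinitely many roots. So $J\equiv1$ and $A_q=0$. Lemma 7(b) completes the proof of Theorem 1. ∎

## 6. Proof of Theorem 2(a)

This result is an analogue, for indicator functions, of the harmonic cone conjecture of Agranovsky and Quinto [AQ] for compactly supported data.

Take $\sigma\equiv1$, and put $f=2\chi-1$ and $U=e^{t\Delta}f$. Then $U=0$ on $\Sigma$ and $\pm U>0$ in $\Omega_\pm$. Each $U(\cdot,t)$ is an entire function on $\mathbb C^N$.

Assume that $f(R\,\cdot)$ does not tend weak-\* to zero. This is the case under the perimeter condition, since then some sequence $f(R_i\,\cdot)$ converges in $L^1(B_1)$ to a function with values $\pm1$.

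**Step 1: $\Sigma$ is algebraic.** Along some sequence $t_i\to\infty$, $U(\sqrt{t_i}\,x,t_i)$ converges locally smoothly to a nonzero analytic function. So for some $M$, the Taylor polynomial of degree $M$ of $U(\cdot,t_i)$ at $0$ has norm at least $ct_i^{-M/2}$. Also $|D^{M+1}U|\le Ct^{-(M+1)/2}$. Normalizing and passing to the limit gives a nonzero polynomial that vanishes on $\Sigma$.

Let $\phi$ be the product of its distinct real irreducible factors that vanish on some open piece of $\Sigma_{\rm reg}$. By density, $\phi=0$ on $\Sigma$.

Each of these factors has a real zero set of dimension $N-1$, so it is irreducible over $\mathbb C$. The smooth part of its complex zero set is connected, so $U(\cdot,t)$ vanishes on that whole set. Hence $U=\phi g$ with $g(\cdot,t)$ entire, and $\Sigma=\{\phi=0\}$.

By Hopf's lemma, $g$ has no real zeros outside $\{\phi=|\nabla\phi|=0\}$. That set has dimension at most $N-2$ and does not disconnect $\mathbb R^N$. After changing the sign of $\phi$ if necessary, $g\ge0$ and $f=\operatorname{sign}\phi$.

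**Step 2: large-time behaviour.** Let $n=\deg\phi$, and let $\phi_n$ be the top homogeneous part of $\phi$. As $t\to\infty$, locally uniformly on $\mathbb C^N$,
$$U(\sqrt t z,t)\to U_\infty:=e^\Delta\operatorname{sign}\phi_n,\qquad t^{-n/2}\phi(\sqrt tz)\to\phi_n .$$
Apply Cauchy's formula on circles that avoid the zeros of $\phi_n$. It shows that $t^{n/2}g(\sqrt tz,t)$ converges locally uniformly to an entire function $g_\infty$, with $U_\infty=\phi_ng_\infty$.

If $g_\infty(0)=0$, all derivatives of $U_\infty$ of order at most $n$ vanish at $0$. Then $\operatorname{sign}\phi_n$ is orthogonal in $L^2(G_1dy)$ to every polynomial of degree at most $n$. It is not orthogonal to $\phi_n$. So $g_\infty(0)>0$, and we normalize $\phi$ to make $g_\infty(0)=1$.

In the same way, we may divide the limit $tU_t(\sqrt tz,t)\to-\frac12z\cdot\nabla U_\infty$ by $t^{-n/2}\phi(\sqrt tz)$. Setting $z=x/\sqrt t$, we obtain, locally smoothly in $x$,
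$$t^{n/2}U\to\phi,\qquad t^{n/2+1}\Delta U\to-\tfrac n2\phi. \tag{11}$$

Put $B=D^2g_\infty(0)$ and $b(t)=t^{n/2+1}\nabla g(0,t)=O(\sqrt t)$. For a symmetric matrix $C$, write $\Delta_C=\operatorname{tr}(CD^2)$. The product rule gives
$$t^{n/2+1}\Delta_CU=t(1+o(1))\Delta_C\phi+2\big(CBx+Cb(t)\big)\cdot\nabla\phi+\operatorname{tr}(CB)\phi+o(1). \tag{12}$$

**Step 3: affine symmetries.** Call a matrix $C$ *admissible* if $(Cx+b)\cdot\nabla\phi=c\,\phi$ for some vector $b$ and number $c$. The terms of degree $n$ show that $c=c(C)$ is determined by $C$.

Suppose that the left side of (12) tends to $-\frac\gamma2\phi$ for a number $\gamma$. Dividing by $t$ gives $\Delta_C\phi=0$. The space $\{b\cdot\nabla\phi:b\in\mathbb R^N\}$ is finite-dimensional, hence closed. So we also get
$$CB\text{ is admissible},\qquad 4c(CB)+2\operatorname{tr}(CB)=-\gamma. \tag{13}$$
By (11), this applies to $C=I$ with $\gamma=n$. Thus $\phi$ is harmonic, $B$ is admissible, and
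$$4c(B)+2\operatorname{tr}B=-n. \tag{14}$$

It also applies to every symmetric admissible $C$, with $\gamma=c(C)$. Indeed, the flow of $X=(Cx+b)\cdot\nabla$ preserves $f=\operatorname{sign}\phi$. So
$$0=e^{t\Delta}(Xf)=XU+2t\Delta_CU,$$
and (11) gives the required limit.

By induction, all powers $B^j$ with $j\ge1$ are admissible. So is the orthogonal projection $\Pi$ onto the range of $B$, which is a linear combination of these powers. Since $\Pi B=B$, comparing (13) for $C=\Pi$ with (14) gives $c(\Pi)=n$.

After a translation, $(\Pi x+b)\cdot\nabla\phi=n\phi$ with $b\in\ker\Pi$. Let $\phi^{(j)}$ be the part of $\phi$ that is homogeneous of degree $j$ in $\Pi x$. Then $b\cdot\nabla\phi^{(j)}=(n-j)\phi^{(j)}$. The operator $b\cdot\nabla$ is nilpotent on polynomials, so $\phi=\phi^{(n)}$. As $\deg\phi=n$, the polynomial $\phi$ is homogeneous. ∎

## 7. Proof of Theorem 2(b)

By Section 2, $\Sigma$ is analytic. By (2), $Q_+=Q_-$, so $b_1=b_3=b_5=0$.

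**Step 1: three equations.** From $b_1=0$ we get $H=0$. Then (3) gives
$$\psi_0=\tfrac14p_2s^2+\tfrac16p_3s^3+O(s^4),\qquad \psi_1=\tfrac14p_2s+\tfrac14p_3s^2+O(s^3),\qquad b_3=\tfrac14p_3 .$$
So $p_1=p_3=0$. The three principal curvatures are therefore $\kappa,-\kappa,0$, and $h$ is odd in $s$.

We have $\Delta_s=\Delta_0+2s\operatorname{div}(A\nabla\,\cdot)+O(s^2)$. Put $E=2\operatorname{div}(A\nabla p_2)$. Let $\psi_j^*$ be the part of $\psi_j$ that is odd in $s$ for even $j$, and even in $s$ for odd $j$. Then $\psi_0^*=0$, and (3) gives successively
$$2\partial_s\psi_1^*=\tfrac14Es^3+O(s^5),\qquad 2\partial_s\psi_2^*=\left(\tfrac38+\tfrac14\right)Es^2+O(s^4),$$
$$2\partial_s\psi_3^*=\tfrac58Es+O(s^3),\qquad 2\partial_s\psi_4^*=\tfrac5{16}E+O(s^2).$$
So $b_5=0$ means $E=0$. Since $\operatorname{div}A=\nabla H=0$, this reads
$$\operatorname{tr}(A\,\nabla^2p_2)=0. \tag{15}$$
For surfaces, this is the divergence condition of [BSv].

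**Step 2: structure equations.** Assume that $\Sigma$ is not a hyperplane, and work locally where $\kappa\ne0$. Let $T$ be a unit field spanning $\ker A$. By (Q3), its integral curves lie on complete lines in $\Sigma$, which we call rulings.

Complete $T$ to an orthonormal tangent frame by vectors $e_1,e_2$ that are constant along the rulings. Put $e=e_1+ie_2$. Then $Ae=\alpha\bar e$ for a complex function $\alpha$, and $p_2=2|\alpha|^2$. The Codazzi equation $(\nabla_TA)e=-A\nabla_eT$ gives a function $\zeta$ with
$$\nabla_eT=\zeta e,\qquad T\alpha=-\zeta\alpha .$$
By orthonormality, there is a function $\gamma$ with
$$\nabla_ee=\gamma e,\qquad\nabla_{\bar e}e=-\bar\gamma e-2\bar\zeta T,\qquad[e,\bar e]=\bar\gamma e-\gamma\bar e-2(\zeta-\bar\zeta)T. \tag{16}$$
The Gauss equations $R(T,e)T=0$ and $R(e,\bar e)T=0$ give $T\zeta=-\zeta^2$ and $\bar e\zeta=0$.

**Step 3: $\zeta\equiv0$.** Otherwise, work where $\zeta\ne0$ and put $y=1/\zeta$. Then $Ty=1$ and $\bar ey=0$. The function $\alpha_0=\alpha y$ is nonzero and constant along rulings.

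On a ruling with arclength $r$, we have $y=y_0+r$ and $p_2|y|^2=2|\alpha_0|^2$. By analyticity this holds on the whole line. Hence **$y$ is not real.**

The field $X=ye$ commutes with $T$, so it preserves the class of functions that are constant along rulings. The function $y\gamma=\frac12\langle D_Xe,\bar e\rangle$ belongs to this class. So does $\mu=Xy$, because $T\mu=X(Ty)=0$. Moreover $X\bar y=0$.

Put $F=|\alpha|^2=|\alpha_0|^2/(y\bar y)$. Equation (15) says that $\bar\alpha(eeF-\gamma\,eF)$ has zero real part. Using $e=y^{-1}X$, we compute
$$\bar\alpha(eeF-\gamma\,eF)=\bar y^{-2}\left(3\bar\alpha_0|\alpha_0|^2\mu^2y^{-5}+c_4y^{-4}+c_3y^{-3}\right),$$
where $c_3,c_4$ are constant along rulings.

On each ruling, the sum of this expression and its conjugate is a rational function of $r$ that vanishes identically. The conjugate term has a pole of order at most two at $r=-y_0$, since $y_0\ne\bar y_0$. So the fifth-order pole must be absent, and $\mu=0$.

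Thus $ey=\bar ey=0$. Applying the bracket in (16) to $y$ gives $\zeta=\bar\zeta$. This contradicts the fact that $y$ is not real.

**Step 4: conclusion.** Since $\zeta\equiv0$ and $AT=0$, the field $T$ is locally a constant vector. By analyticity, this vector is tangent to all of $\Sigma$. So $\Omega=\Omega'\times\mathbb R$, where $\Omega'\subset\mathbb R^3$ is stationary with $a\equiv\frac12$ and has a connected, nonflat interface. By Nitsche's theorem, that interface is a helicoid. ∎

**Proof of Corollary 3.** By Theorem 1, we may assume that $\sigma_+=\sigma_-$ and $a\equiv\frac12$. Then $\Sigma$ is minimal.

For (a), an entire minimal graph has area at most $CR^{N-1}$ in $B_R$. So it is a cone by Theorem 2(a), and a cone that is $C^1$ at its vertex is a hyperplane.

For (b), use minimality if $N=2$, Nitsche's theorem if $N=3$, and Theorem 2(b) if $N=4$. ∎
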